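\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ddb}{i\partial\bar\partial}

\title[Ambient spaces and closed Einstein manifolds]{Global ambient spaces and closed Einstein manifolds of negative scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{ambient metric, Einstein manifold, generic holonomy, stability, renormalized volume}
\subjclass[2020]{Primary 53C25; Secondary 53C29, 32Q20, 22E40}

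\begin{document}
\begin{abstract}
We construct closed simply connected Einstein manifolds with negative scalar curvature and holonomy $SO(n)$ in every even dimension $n\ge4$. In dimension four they are neither complex nor symplectic. We obtain them by exchanging one global ambient space for another with the same asymptotics, at many places in an arithmetic quotient of a polydisc, using different complex structures at different places. The same exchange, applied to weighted ambient spaces of a circle, produces unstable closed Einstein manifolds of negative scalar curvature in every dimension $n\ge4$.
\end{abstract}
\maketitle

\section{Introduction}

If $(X^n,g)$ satisfies $\Ric=-(n-1)g$, then the Lorentzian cone $-ds^2+s^2g$ is Ricci flat. When $g$ is conformally compact, this cone is one half of a Fefferman--Graham ambient space~\cite{FG} for the conformal boundary, and the boundary determines $g$ to high order at infinity. The prototype is Fefferman's construction for complex domains~\cite{Fe}, in which the unknown is a volume form.

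Case and Khaitan~\cite{CK} carried the theory over to smooth metric measure spaces with a finite dimensional parameter $m$, and Khaitan~\cite{Kh} treated manifolds with density, where $m=\infty$. After proving that the formal ambient space is unique, Khaitan turns to \emph{global} ambient spaces, on which the equations hold exactly. These correspond to Ricci flows, and their renormalized volume yields Perelman's functionals.

Our construction also concerns global rather than formal solutions. In the complex setting, and for finite $m$, two global solutions can agree asymptotically and yet have different topology. If a large piece of one occurs inside a closed space, it can be exchanged for the other. We always work on the slice $s=1$, and our proofs do not depend on the theorems of~\cite{Kh}.

Few sources of closed Einstein manifolds with negative scalar curvature are known; see~\cite{An2,FP}. Up to products, they are the locally symmetric spaces, the K\"ahler--Einstein manifolds of Aubin and Yau, the Dehn fillings of Anderson and Bamler~\cite{An1,Ba}, and the branched covers of Fine--Premoselli and Hamenst\"adt--J\"ackel~\cite{FP,HJ}. Those which are not K\"ahler have infinite fundamental group. It has therefore been an open problem, to our knowledge in every dimension, whether a closed \emph{simply connected} Einstein manifold of negative scalar curvature can have generic holonomy. This is the negative counterpart of the well-known problem for Ricci-flat metrics~\cite{Be}. Our main result solves it.

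\begin{theorem}\label{main}
For every even $n\ge4$ there are closed simply connected $n$-manifolds, with arbitrarily large second Betti number, which carry Einstein metrics of negative scalar curvature and holonomy $SO(n)$. For $n=4$ they admit neither a complex nor a symplectic structure.
\end{theorem}

A product of $k$ hyperbolic planes is K\"ahler for $2^k$ complex structures. We resolve each singular point of an irreducible quotient by a K\"ahler--Einstein model, choosing the complex structure according to the point. The resolution kills the elliptic elements of the lattice, and Margulis's normal subgroup theorem then makes the fundamental group finite.

The idea of mixing orientations in a resolution goes back to Page. It was studied for the Kummer construction by Brendle and Kapouleas~\cite{BK}, who found an obstruction. In our setting a spectral gap and an involution remove all obstructions. The plan of gluing in congruence covers, weighing the size of the gluing region against the decay of the error, is due to Fine and Premoselli~\cite{FP}.

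Our second application concerns the \emph{Einstein operator} $P=\nabla^*\nabla-2\mathring R$ on symmetric $2$-tensors. The \emph{coindex} of a closed Einstein manifold is the number of negative eigenvalues of $P$ on transverse traceless (TT) tensors. The manifold is \emph{unstable} if its coindex is positive. Negatively curved Einstein metrics and negative K\"ahler--Einstein metrics have coindex zero~\cite{Be,Ko}. Dai~\cite{Da} asked whether this holds for all closed Einstein manifolds of nonpositive scalar curvature; see also~\cite{Kr}. It does not.

\begin{theorem}\label{unstable}
Let $n\ge4$ and $l\ge1$. There is a closed connected $n$-manifold with metrics $g^{(0)},\dots,g^{(l)}$ such that $\Ric(g^{(j)})=-(n-1)g^{(j)}$, the coindex of $g^{(j)}$ is at least $j$, and
\[\vol(g^{(0)})<\vol(g^{(1)})<\dots<\vol(g^{(l)}).\]
\end{theorem}

Neither theorem addresses the Ricci-flat case, and Theorem~\ref{main} leaves odd dimensions open.

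Both results rest on one gluing statement, for which we need some terminology. Throughout, a bound $O(\cdot)$ on a tensor includes the same bound on each of its covariant derivatives.

\begin{definition}
A \emph{model} is a complete noncompact locally symmetric orbifold $(Z,g_Z)$ with compact singular set, with $\Ric=-\lambda g_Z$ for some $\lambda>0$, and with $P$ bounded below by a positive constant. It comes with a proper function $r\ge0$ such that $dr=O(r)$ at infinity.

A \emph{filling of order $\beta>0$} is a complete Einstein manifold $(X,g_X)$ of bounded geometry, identified with $Z$ outside compact sets so that $g_X-g_Z=O(r^{-\beta})$. It is \emph{nondegenerate} if $P$ has no $L^2$ kernel on $X$. For large $T$, we write $Z_T$ and $X_T$ for the complements of $\{r\ge T\}$.
\end{definition}

\begin{theorem}\label{exchange}
Fix a model $Z$ and finitely many nondegenerate fillings of order $\beta$. Let $N_i$ be closed orbifolds with the same universal cover as $Z$, containing $\nu_i$ disjoint isometric copies of $Z_{3T_i}$, where $T_i\to\infty$. Suppose that for some $c>0$:
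\begin{enumerate}[label=(\roman*)]
\item outside the copies of $Z_{T_i}$, each $N_i$ is smooth with injectivity radius at least $c$;
\item $P\ge c$ on $N_i$; and
\item $\nu_iT_i^{-2\beta}\vol(Z_{2T_i})\to0$.
\end{enumerate}
Form $M_i$ by replacing each copy of $Z_{T_i}$ with $X_{T_i}$, for one of the fillings $X$. Let $g_i$ equal $g_X$ on $X_{T_i}$, the original metric outside the copies of $Z_{2T_i}$, and $g_Z+O(r^{-\beta})$ in between, uniformly in $i$. Then for large $i$ there is a metric $\hat g_i$ on $M_i$ with $\Ric(\hat g_i)=-\lambda\hat g_i$, and $\hat g_i-g_i\to0$ in $H^2$ and in $C^2$.

Suppose that each $(M_i,g_i)$ has an isometric involution which acts on every $X_{T_i}$ as a fixed isometry $\iota$ of $X$ preserving $r$. Then nondegeneracy is needed only for $\iota$-invariant tensors.
\end{theorem}

Section~\ref{background} collects facts about $P$, and Section~\ref{sec:exchange} proves Theorem~\ref{exchange}. Sections~\ref{polydisc} and~\ref{arithmetic} provide the filling and the orbifolds for Theorem~\ref{main}, which is proved in Section~\ref{holonomy}. Section~\ref{circle} provides the fillings for Theorem~\ref{unstable}, which is proved in Section~\ref{volume}.

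\section{Background}\label{background}

In this section, we fix conventions and record lower bounds for $P$. The identities are in~\cite[Chapters 1 and 12]{Be}.

We write $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$, with the sign for which $\mathring Rg=\Ric$. Let $\delta=-\operatorname{div}$, and let $\mathcal B_gh=\delta h+\frac12d\tr h$ be the Bianchi operator. Put $E(g)=\Ric(g)+\lambda g$. For any metric,
\begin{equation}\label{linearization}
E'(h)=\tfrac12(Ph+E\circ h+h\circ E)-\delta^*\mathcal Bh,\qquad
2\mathcal B\delta^*=\nabla^*\nabla-\Ric.
\end{equation}
Suppose now that $g$ is complete, of bounded curvature, and that $E(g)=0$. Then
\begin{equation}\label{TT}
\tr Ph=(\nabla^*\nabla+2\lambda)\tr h,\qquad \delta Ph=(\nabla^*\nabla+\lambda)\delta h.
\end{equation}
Hence an $L^2$ eigentensor with nonpositive eigenvalue is TT. Koiso's Weitzenb\"ock formula gives
\begin{equation}\label{koiso}
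\int\langle Ph,h\rangle\ge\int\bigl(\lambda|h|^2-\langle\mathring Rh,h\rangle\bigr).
\end{equation}
In particular $P\ge n-2$ on a hyperbolic $n$-manifold.

If $g$ is also K\"ahler, then $P$ preserves Hermitian and skew-Hermitian tensors~\cite{Ko}. On the former it corresponds to the Hodge Laplacian on $(1,1)$-forms plus $2\lambda$. On the latter it corresponds to twice the $\bar\partial$-Laplacian on $(0,1)$-forms with values in the holomorphic tangent bundle $\Theta$.

We need one result on automorphic forms. It follows from the Jacquet--Langlands correspondence~\cite{JL} and the Gelbart--Jacquet bound~\cite{GJ}; see~\cite{Vi}.

\begin{theorem}\label{selberg}
Let $B$ be a quaternion division algebra over a totally real field, split at exactly $k\ge1$ real places. Let $\Gamma'$ be a principal congruence subgroup of the norm one group of a maximal order. On functions in $L^2(\Gamma'\backslash SL_2(\R)^k)$ which have mean zero and are fixed by the $j$-th copy of $SO(2)$, the nonnegative hyperbolic Laplacian of the $j$-th factor is at least $3/16$.
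\end{theorem}

Give the unit disc $\D$ the metric of curvature $-1$, so that $\D^k$ is Einstein with $\lambda=1$.

\begin{lemma}\label{gap}
Let $k\ge2$. Then $P\ge1/4$ on $\D^k$. If $\Gamma'$ is as in Theorem~\ref{selberg} and torsion free, then $P\ge3/16$ on $\Gamma'\backslash\D^k$.
\end{lemma}

\begin{proof}
Let $T_j$ be the cotangent bundle of the $j$-th factor. The symmetric tensors split into parallel subbundles: the traces of the factors, the products $T_i\otimes T_j$ with $i<j$, and the trace-free parts $S_0^2T_j$. On these $\mathring R$ equals $-1$, $0$ and $1$ respectively. So $P\ge2$ on the first kind.

Let $\nabla^{(j)}$ denote differentiation along the $j$-th factor. The Bochner formula in that factor gives $\|\nabla^{(j)}h\|^2\ge\|h\|^2$ on the second kind, and $\|\nabla^{(j)}h\|^2\ge2\|h\|^2$ on the third. On $S^2_0T_j$ we therefore have $\int\langle Ph,h\rangle\ge\|\nabla^{(i)}h\|^2$ for any $i\ne j$.

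Such a tensor is a function on the group with nonzero weight for the $j$-th circle and weight zero for the $i$-th. We conclude by Theorem~\ref{selberg} on the quotient, and by the bound $1/4$ for the spectrum of $\D$ on $\D^k$.
\end{proof}

\section{Exchanging global ambient spaces}\label{sec:exchange}

In this section, we prove Theorem~\ref{exchange}. We drop the index $i$. Constants do not depend on it, and $\|\cdot\|$ is the $L^2$ norm. In the equivariant case all tensors are taken to be invariant.

\begin{proof}[Proof of Theorem~\ref{exchange}]
Since $g_X-g_Z\to0$, the operator $P$ of a filling is uniformly positive on tensors supported far out. So zero is not in its essential spectrum, and nondegeneracy gives $\|h\|\le C\|Ph\|$ on $X$.

By (i), the manifolds $(M,g)$ have uniformly bounded geometry. Sobolev embeddings and elliptic estimates therefore hold with uniform constants. On the $a$-th copy of $X_T$, let $\chi_a$ be a fixed function of $\log r/\log T$ which equals $1$ for $r\le T^{1/2}$ and vanishes near $r=T$. Put $\chi_0=1-\sum\chi_a$. The first two derivatives of these functions are at most $C/\log T$, and at most two of them are nonzero at any point.

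On the support of $\chi_0$, the metric $g$ is within $CT^{-\beta/2}$ of the metric of $N$ in $C^2$. Using (ii) there, we obtain
\begin{align*}
\|h\|^2\le2\sum_{a\ge0}\|\chi_ah\|^2&\le C\sum_{a\ge0}\|P(\chi_ah)\|^2+o(1)\|h\|_{H^2}^2\\
&\le C\|Ph\|^2+o(1)\|h\|^2_{H^2}.
\end{align*}
The estimate $\|h\|_{H^2}\le C(\|Ph\|+\|h\|)$ absorbs the last term. Fix an integer $s>n/2$. As $P$ is self-adjoint, $P\colon H^{s+2}\to H^s$ has a uniformly bounded inverse.

Following Biquard~\cite{Bi}, set
\[\Phi(h)=E(g+h)+\delta^*_{g+h}\mathcal B_gh.\]
The tensor $\Phi(0)=E(g)$ is $O(T^{-\beta})$ and is supported where $T\le r\le2T$. By (iii) it tends to zero in $H^s$. Since $H^s$ is an algebra, \eqref{linearization} shows that $\Phi'(0)-\frac12P\to0$ in operator norm. For the same reason $\Phi''$ is uniformly bounded on a fixed small ball in $H^{s+2}$. The contraction principle gives a solution of $\Phi(h)=0$ with $\|h\|_{H^{s+2}}\to0$. It tends to zero in $C^2$, and is smooth by elliptic regularity.

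Put $\hat g=g+h$ and $\omega=\mathcal B_gh$. Applying $\mathcal B_{\hat g}$ to $\Phi(h)=0$ gives $(\nabla^*\nabla-\Ric)\omega=0$ for the metric $\hat g$. Its Ricci curvature is negative for large $i$. Hence $\omega=0$ and $E(\hat g)=0$.
\end{proof}

\section{A filling of the polydisc quotient}\label{polydisc}

In this section, we construct the filling used for Theorem~\ref{main}. Fix $k\ge2$ and an odd prime $p>k$. Let the group $\mu_p$ of $p$-th roots of unity act on $\D^k$ by scalars, and put
\[Z=\D^k/\mu_p,\qquad r=c_1\cdots c_k,\qquad c_j=\cosh\operatorname{dist}(0,z_j).\]
By Lemma~\ref{gap}, $Z$ is a model. The area element of the $j$-th disc is $dc_j\,d\theta_j$, so
\begin{equation}\label{growth}
\vol(Z_T)\le CT(\log T)^{k-1}.
\end{equation}

Let $Y\to Z$ be the resolution obtained by blowing up the origin and dividing by $\mu_p$. It is a neighborhood of the zero section $\Sigma$ in the line bundle $\cO(-p)\to\PP^{k-1}$, and it retracts onto $\Sigma$. A typical chart is $s=z_1^p$, $u_j=z_j/z_1$ for $j\ge2$. Let $\iota$ be induced by $z\mapsto-z$. It multiplies the fibers of $\cO(-p)$ by $-1$.

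\begin{lemma}\label{Y}
$Y$ has an $\iota$-invariant K\"ahler--Einstein metric which makes it a filling of $Z$ of order $\beta=1+1/k$.
\end{lemma}

\begin{proof}
The K\"ahler form of $\D^k$ is $\omega_0=\ddb\log\mathcal K_0$, where $\mathcal K_0=\prod(1-|z_j|^2)^{-2}$. Moreover $\omega_0^k$ is a constant multiple of $\mathcal K_0|dz|^2$, where $dz=dz_1\wedge\dots\wedge dz_k$. We replace this density by the Bergman density of $Y$, given by
\[\mathcal K=\sum_{\xi\in\mu_p}\xi^k\prod_j(1-\xi|z_j|^2)^{-2}
=p\sum_{p\,\mid\,|\alpha|+k}\ \prod_j(\alpha_j+1)\,|z^\alpha|^2.\]
If $|\alpha|=p-k+pb$, then $z^\alpha dz=p^{-1}s^bu_2^{\alpha_2}\cdots u_k^{\alpha_k}\,ds\wedge du$. Since $p>k$, the monomials $1,u_2,\dots,u_k,s$ all occur. Hence $\Omega=(\mathcal K/\mathcal K_0)\omega_0^k$ extends to a smooth positive volume form on $Y$, and $\omega_1=\ddb\log\Omega$ is a K\"ahler form. The identity
\[\frac{1-|z_j|^2}{1-\xi|z_j|^2}=\frac2{1+\xi+(1-\xi)c_j}\]
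gives $\mathcal K/\mathcal K_0=1+O(r^{-2})$. So $\omega_1=\omega_0+O(r^{-2})$ is complete with bounded geometry, and $f=\log(\Omega/\omega_1^k)=O(r^{-2})$.

In this situation the theorem of Cheng and Yau~\cite{CY} gives a unique $\varphi=O(1)$ such that $\omega=\omega_1+\ddb\varphi$ is uniformly equivalent to $\omega_1$ and
\[\omega^k=e^{\varphi+f}\omega_1^k.\]
Then $\Ric(\omega)=-\omega$, and $\omega$ is $\iota$-invariant by uniqueness.

It remains to estimate $\varphi$. Any limit of its translates along a divergent sequence of points is a bounded solution of the same problem on $(\D^k,\omega_0)$ with $f=0$. Such a limit vanishes by uniqueness. Hence $\varphi$ and its derivatives tend to zero at infinity. Write the equation as
\[(L-1)\varphi=f,\qquad L=\int_0^1\tr_{\omega_1+t\,\ddb\varphi}\ddb\,dt.\]
At infinity the coefficients of $L$ approach those of $\frac12\Delta$, where $\Delta=\operatorname{div}\nabla$ is the Laplacian of $\D^k$. From $\Delta c_j=2c_j$ and $|\nabla c_j|^2=c_j^2-1$ we get
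\[\tfrac12\Delta r^{-\beta}\le\tfrac k2\beta(\beta-1)r^{-\beta}\le\tfrac34r^{-\beta}.\]
So $(L-1)r^{-\beta}\le-\frac18r^{-\beta}$ outside a compact set. Since $\beta\le2$, the maximum principle applied to $\pm\varphi-Cr^{-\beta}$ gives $|\varphi|\le Cr^{-\beta}$. Schauder estimates give $\varphi=O(r^{-\beta})$.
\end{proof}

\begin{lemma}\label{Ynondeg}
On $Y$, the operator $P$ has no $\iota$-invariant $L^2$ kernel.
\end{lemma}

\begin{proof}
By Section~\ref{background}, it suffices to show that every $\iota$-invariant $L^2$ harmonic $\Theta$-valued $(0,1)$-form $\mu$ vanishes.

The map $Y\to Z$ is proper, $Z$ is Stein, and only the fiber over the origin has positive dimension. So $H^1(Y,\Theta)$ is the stalk there of the first direct image, and it can be computed algebraically on the total space of $\pi\colon\cO(-p)\to\PP^{k-1}$. There $\Theta$ is an extension of $\pi^*\Theta_{\PP^{k-1}}$ by $\pi^*\cO(-p)$, and
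\[H^1(\pi^*\mathcal E)=\bigoplus_{b\ge0}H^1(\PP^{k-1},\mathcal E(bp)).\]
For these two bundles the only nonzero summand is $H^1(\PP^1,\cO(-p))$, which occurs for $k=2$ and $b=0$. The involution acts on it by $-1$. Hence $\mu=\bar\partial v$ for some smooth vector field $v$.

Let $\chi$ have compact support and equal $1$ near $\Sigma$. The form $\mu-\bar\partial(\chi v)$ vanishes near $\Sigma$, so it lifts to a $\bar\partial$-closed $L^2$ form on $\D^k$. The $\bar\partial$-Laplacian of $\D^k$ is the sum of those of the factors, and it is uniformly positive on each component $d\bar z_i\otimes\partial_{z_j}$. Indeed, if $i\ne j$ the $j$-th factor acts on vector fields, and if $i=j$ any other factor acts on functions.

The lifted form therefore equals $\bar\partial\eta$ with $\eta\in L^2$, and by averaging we may take $\eta$ to be $\mu_p$-invariant. Near the origin $\eta$ is holomorphic, and invariance forces $\eta(0)=0$. So $\eta$ induces a smooth vector field on $Y$. Now $\mu=\bar\partial(\chi v+\eta)$ has an $L^2$ primitive. Since $\bar\partial^*\mu=0$ and $Y$ is complete, $\mu=0$.
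\end{proof}

\begin{lemma}\label{Yhol}
The holonomy group of $Y$ is $U(k)$.
\end{lemma}

\begin{proof}
$Y$ is complete and simply connected, and every compact irreducible subvariety of positive dimension lies in $\Sigma$. Suppose that $Y=Y_1\times Y_2$ is a nontrivial K\"ahler product. We may assume that the projection $\Sigma_1\subset Y_1$ of $\Sigma$ has positive dimension. Then $\Sigma_1\times Y_2\subset\Sigma$, so $Y_2$ is compact. But then $Y_1\times Y_2\subset\Sigma$, which is absurd. So $Y$ is irreducible. It is not symmetric, because it has negative Ricci curvature and is not contractible. Berger's theorem leaves only $U(k)$.
\end{proof}

\section{Arithmetic quotients}\label{arithmetic}

In this section, we construct closed orbifolds containing large pieces of $Z$. Our reference for quaternion algebras is~\cite{Vo}.

Let $\zeta$ be a primitive $p$-th root of unity, and put $\tau=\zeta+\zeta^{-1}$ and $\mathbf j=\zeta-\zeta^{-1}$. Let $F$ be the compositum of $\mathbb Q(\tau)$ with a totally real field of degree $k$ which is unramified at $p$. Then $[F:\mathbb Q(\tau)]=k$, and the quadratic extension $K=F(\zeta)$ is ramified at every prime $v\mid p$. Let $\sigma_1,\dots,\sigma_k$ be the real places of $F$ which send $\tau$ to $2\cos(2\pi/p)$. The integer $\mathbf j^2=\tau^2-4$ is totally negative, and is a unit away from $p$.

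An element of $SL_2(\R)^k$ whose components all have trace $2\cos(2\pi/p)$ fixes one point of $\D^k$. It rotates the $i$-th factor through $4\pi\epsilon_i/p$, where $\epsilon_i=\pm1$. We call $\epsilon=(\epsilon_1,\dots,\epsilon_k)$ its \emph{type}. It acts as a scalar for the parallel complex structure $J^\epsilon=\epsilon_1J_1\oplus\dots\oplus\epsilon_kJ_k$.

\begin{lemma}\label{algebra}
There is a quaternion algebra $B\supset K$ over $F$ whose split real places are $\sigma_1,\dots,\sigma_k$ and which is ramified at all $v\mid p$. It has a maximal order $\Lambda$ containing $\zeta$ and a second element $\zeta'$ of norm $1$ and trace $\tau$, whose type differs from that of $\zeta$ in the first entry only.
\end{lemma}

\begin{proof}
Choose an algebraic integer $a\in F$ such that:
\begin{enumerate}[label=(\roman*)]
\item $a\equiv1\bmod2$, and $a^2-1$ is a nonzero nonsquare modulo each $v\mid p$;
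\item $\sigma_1(a)<-1$, $\sigma_i(a)>1$ for $i\ge2$, and $|\sigma(a)|<1$ at all other real places.
\end{enumerate}
The first condition holds on some residue class modulo $2p$. Indeed, for a nonsquare $e$ in a finite field of odd order, the conic $a^2-ey^2=1$ has more than two points. The second condition holds on coordinate boxes in $F\otimes\R$ of arbitrarily large volume. By Dirichlet's unit theorem, multiplication by a unit makes the sides of a box comparable. So a box of large volume meets every residue class, and $a$ exists.

Let $B=K\oplus Kb$, with $b^2=(1-a^2)\mathbf j^2$ and $bx=\bar xb$. A real place is split exactly when $b^2>0$ there, that is, when $a^2>1$. We have $b^2=(a^2-1)N_{K/F}(\mathbf j)$. A unit which is a nonsquare modulo $v$ is not a norm from a tamely ramified quadratic extension, so $B$ is ramified at each $v\mid p$.

The element $\mathbf j'=a\mathbf j+b$ has square $\mathbf j^2$. Hence $\zeta'=\frac12(\tau+\mathbf j')$ has norm $1$ and trace $\tau$. The number $\trd(\zeta\zeta')=\frac12(1+a)\tau^2-2a$ is integral, so $1,\zeta,\zeta',\zeta\zeta'$ span an order. Let $\Lambda$ be a maximal order containing it. Finally, $\mathbf j$ and $\mathbf j'$ lie in the same half of the elliptic cone of $\mathfrak{sl}_2(\R)$ at $\sigma_i$ exactly when $\sigma_i(a)>0$. This gives the statement about types.
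\end{proof}

As $B$ is a division algebra, the norm one group $\Lambda^1$ is a cocompact irreducible lattice in $SL_2(\R)^k$. Let $\fq$ be a prime of $F$ of large norm $q$. By strong approximation, reduction maps $\Lambda^1$ onto $SL_2(\mathbb F_q)$. Its kernel $\Gamma(\fq)$ is torsion free. Put
\[\Gamma=\langle\zeta\rangle\,\Gamma(\fq),\qquad N_\fq=\Gamma\backslash\D^k.\]

Each nontrivial point stabilizer in $\Gamma$ has order $p$ and a unique generator $\gamma\equiv\zeta\bmod\fq$. The possible traces of elements of order $p$ are distinct modulo $\fq$, so $\trd\gamma=\tau$. Thus the singular points of $N_\fq$ are isolated, and each has a type. We identify a neighborhood of a singular point of type $\epsilon$ with a neighborhood of the origin in $Z$, by an isometry which is holomorphic for $J^\epsilon$.

\begin{lemma}\label{orbifold}
There are $c,C>0$ such that the following hold for large $q$.
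\begin{enumerate}[label=(\roman*)]
\item $N_\fq$ has at most $Cq$ singular points. At least $cq$ have the type of $\zeta$, and at least $cq$ have the type of $\zeta'$.
\item The singular points have disjoint neighborhoods isometric to $Z_{cq}$. Outside the copies of $Z_{cq/3}$, the injectivity radius is bounded below independently of $q$.
\item $N_\fq$ has an isometric involution which acts on each of these neighborhoods as $z\mapsto-z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The group $\Lambda^1$ has finitely many conjugacy classes of elements of order $p$. Let $\gamma\equiv\zeta$ represent one of them. Then $g\gamma g^{-1}\equiv\zeta$ exactly when the reduction of $g$ lies in the centralizer of $\zeta$ in $SL_2(\mathbb F_q)$, which has order $q\pm1$. The centralizer of $\gamma$ in $\Lambda^1$ fixes a point, so it has bounded order. Hence this class contributes between $cq$ and $q+1$ singular points.

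The reductions of $\zeta$ and $\zeta'$ have the same separable characteristic polynomial, so they are conjugate in $GL_2(\mathbb F_q)$. They are conjugate in $SL_2(\mathbb F_q)$, because the determinant is surjective on a maximal torus. So the class of $\zeta'$ also has a representative congruent to $\zeta$. Conjugation in $SL_2(\R)^k$ preserves types, and (i) follows.

(ii) Let $\gamma\ne\gamma'$ be two of the generators, with fixed points $x$ and $x'$. Then $\nrd(\gamma-\gamma')$ is a nonzero element of $\fq^2$. At a ramified real place its absolute value is at most $4$. At $\sigma_i$ its absolute value is
\[|2-\tr(\gamma^{-1}\gamma')|=2\sin^2(2\pi/p)\,|1\mp\cosh\operatorname{dist}(x_i,x_i')|\le4\cosh\operatorname{dist}(x_i,x_i').\]
Put $r(x,y)=\prod\cosh\operatorname{dist}(x_i,y_i)$. Taking the norm to $\mathbb Q$ gives
\[q^2\le4^{[F:\mathbb Q]}\,r(x,x').\]
Since $r(x,x')\le2^kr(x,y)r(x',y)$ for all $y$, the sets $\{r(x,\cdot)<cq\}$ are pairwise disjoint for small $c$. They project to the required neighborhoods.

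Outside the sets $\{r(x,\cdot)<cq/3\}$, the nontrivial torsion elements of $\Gamma$ have large displacement. The elements of infinite order have displacement bounded below, because $\Lambda^1$ is cocompact.

(iii) For a generator $\gamma$ put $\mathbf j_\gamma=\gamma-\gamma^{-1}$. This element has trace zero and totally positive norm $-\mathbf j^2$, and it commutes with $\gamma$. So it acts on each factor as the half-turn about the fixed point of $\gamma$.

Away from $p$, the element $\mathbf j$ is a unit of $\Lambda$. At $v\mid p$, the order $\Lambda_v$ consists of all elements of integral norm, since $B_v$ is a division algebra. It follows that $\mathbf j$ normalizes $\Lambda$, and hence $\Gamma$. It also follows that the norm one element $\mathbf j_\gamma\mathbf j^{-1}$ lies in $\Lambda$. This element is congruent to $1$ modulo $\fq$. So all the $\mathbf j_\gamma$ induce the same involution of $N_\fq$.
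\end{proof}

\section{Fundamental group and holonomy}\label{holonomy}

In this section, we prove Theorem~\ref{main}, with $n=2k$.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $T=cq/3$. Replace each copy of $Z_T$ in $N_\fq$ by $Y_T$, interpolating between the metrics with a cutoff function of $r/T$. Call the resulting manifold $M_\fq$, and the copies of $Y_T$ its \emph{caps}.

We apply the equivariant form of Theorem~\ref{exchange}, using Lemmas~\ref{Y} and~\ref{Ynondeg} and the involution of Lemma~\ref{orbifold}. Hypothesis (i) is part of Lemma~\ref{orbifold}. Hypothesis (ii) follows from Lemma~\ref{gap} on the cover $\Gamma(\fq)\backslash\D^k$. By~\eqref{growth}, the quantity in (iii) is at most
\[Cq\cdot q^{-2-2/k}\cdot q(\log q)^{k-1}=Cq^{-2/k}(\log q)^{k-1},\]
which tends to zero. So for large $q$ there is a metric $\hat g_\fq$ on $M_\fq$ with $\Ric=-\hat g_\fq$.

\emph{The fundamental group.} The regular part of $N_\fq$ has fundamental group $\Gamma$, and the caps are simply connected. By van Kampen's theorem, $\pi_1(M_\fq)$ is the quotient of $\Gamma$ by the normal subgroup generated by its torsion elements. Margulis's theorem~\cite[Chapter IV]{Ma} states that a noncentral normal subgroup of an irreducible lattice in $SL_2(\R)^k$, $k\ge2$, has finite index. Our subgroup contains $\zeta$, so the universal cover $\widetilde M_\fq$ is closed.

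The caps lift to $\widetilde M_\fq$. A line in a copy of $\Sigma$ has intersection number $\pm p$ with that copy and $0$ with the others. Hence $b_2(\widetilde M_\fq)\ge cq$.

\emph{The holonomy.} Suppose that the holonomy of $\widetilde M_\fq$ is not $SO(2k)$ for infinitely many $\fq$. A closed simply connected manifold of negative Ricci curvature is not symmetric. By Berger's theorem, $\widetilde M_\fq$ then has a parallel nontrivial orthogonal projection, a parallel orthogonal complex structure, or, when $k\ge4$, a parallel quaternionic $4$-form.

Restrict this tensor to a cap. A subsequence converges on compact sets to a parallel tensor of the same kind on $Y$, which is fixed by $U(k)$ by Lemma~\ref{Yhol}. The group $U(k)$ is irreducible, and for $k\ge4$ its rank exceeds that of $Sp(k/2)Sp(1)$. So the tensor is a complex structure $I$, and its limit is the complex structure of $Y$ up to sign. We pass to a subsequence for which this convergence holds on one cap with the type of $\zeta$ and on one with the type of $\zeta'$.

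For fixed large $R$, remove the copies of $Y_R$ from $\widetilde M_\fq$. The remaining set $U$ is connected, and each $J^\epsilon$ is globally defined on it. If $R$ and then $q$ are large, the metric and curvature on $U$ are as close as we wish to those of $\D^k$.

Now $I$ commutes with all curvature endomorphisms. Those of $\D^k$ span $J_1,\dots,J_k$, and the only orthogonal complex structures commuting with these are the $J^\epsilon$. So at each point of $U$ the tensor $I$ is close to some $J^\epsilon$, and $\epsilon$ is constant by connectedness. Comparing along $\{r=2R\}$ in the two chosen caps shows that both their types equal $\pm\epsilon$. This contradicts Lemma~\ref{algebra}, since $k\ge2$.

\emph{Dimension four.} For $k=2$ the two types induce opposite orientations. So for either orientation, $\widetilde M_\fq$ contains at least two disjoint embedded spheres of self-intersection $+p$. Hence $b_+>1$, and the Seiberg--Witten invariants vanish because there is an embedded sphere of positive square~\cite[\S2.4]{GS}. A closed symplectic $4$-manifold with $b_+>1$ has a nonzero Seiberg--Witten invariant~\cite{Ta}, so $\widetilde M_\fq$ is not symplectic. A closed simply connected complex surface is K\"ahler, so $\widetilde M_\fq$ is not complex either.
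\end{proof}

\section{Weighted ambient spaces of a circle}\label{circle}

In this section, we study the fillings used for Theorem~\ref{unstable}. Let $n=m+2$ with $m\ge2$, and let $\lambda=m+1$. The metrics
\begin{equation}\label{HP}
g=V^{-1}dr^2+V\,d\tau^2+r^2g_{S^m},\qquad V=r^2+1-ar^{1-m},\quad\tau\in\R/\ell\mathbb Z,
\end{equation}
are Einstein. In the language of~\cite{CK}, the $(r,\tau)$-surface with density $r^m$ is a weighted Poincar\'e space for the circle of length $\ell$. The parameter $a$ enters at order $m+1$, where formal uniqueness ends.

For $a=0$ we get the quotient $Z$ of hyperbolic space by a pure translation of length $\ell$. It is a model by~\eqref{koiso}. For $a=r_0^{m-1}(1+r_0^2)$, the metric closes up smoothly on $\R^2\times S^m$ at $r=r_0$ exactly when
\[\ell=\frac{4\pi r_0}{(m+1)r_0^2+m-1}.\]
For small $\ell$ this equation has two roots $r_-<1<r_+$, and $r_-\to0$ as $\ell\to0$. They give two fillings $X^\pm$ of order $m+1$. These are the metrics of Hawking and Page~\cite{HP}.

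Put $w=ar^{-m-1}$. The sectional curvatures of the base plane, of a mixed plane and of a fiber plane are respectively
\begin{equation}\label{curvatures}
-1+\tfrac{m(m-1)}2w,\qquad-1-\tfrac{m-1}2w,\qquad-1+w.
\end{equation}
The operator $\mathring R$ acts by the negatives of these numbers on trace-free base tensors, mixed tensors and trace-free fiber tensors.

The following lemma is an explicit form of the negative mode found by Gross, Perry and Yaffe~\cite{GPY} for the Schwarzschild metric.

\begin{lemma}\label{negative}
If $r_0\le1/2$, there is a compactly supported $h$ with $\int\langle Ph,h\rangle<0$.
\end{lemma}

\begin{proof}
Write $g=g_B+g_F$ for the splitting into base and fiber. Let $e$ be the unit tensor proportional to $\frac12g_B-\frac1mg_F$. From $|\nabla g_B|^2=2mV/r^2$ and~\eqref{curvatures} we get
\[|\nabla e|^2=(m+2)V/r^2,\qquad2\langle\mathring Re,e\rangle=2+(m-1)(m+2)w.\]
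Let $h=r^{-m-1}e$. Since $V/r^2=1+r^{-2}-w$,
\[\frac{|\nabla h|^2-2\langle\mathring Rh,h\rangle}{|h|^2}=m^2+3m+1+\frac{m^2+3m+3}{r^2}-(2m^2+4m+1)w.\]
For the measure $r^{-m-2}dr$ on $[r_0,\infty)$, the mean of $r^{-2}$ is $\frac{m+1}{m+3}r_0^{-2}$ and the mean of $w$ is $\frac12(1+r_0^{-2})$. The Rayleigh quotient of $h$ is therefore
\[\frac{2m+1}2-\frac{(m-1)(2m+3)}{2(m+3)r_0^2},\]
which is negative for $r_0\le1/2$. As $h\in H^1$, we may cut it off.
\end{proof}

Nondegeneracy of these metrics was studied by Chru\'sciel, Delay and Klinger~\cite{CDK}. We need it only for generic $r_0$, and we obtain this by deforming the fiber to a flat one. Put $\varepsilon=1/r_0$, $x=\varepsilon r$ and $t=\tau/\varepsilon$. Then $g=\bar g_\varepsilon+\varepsilon^{-2}x^2g_{S^m}$, where
\[\bar g_\varepsilon=U^{-1}dx^2+U\,dt^2,\qquad U=x^2+\varepsilon^2-(1+\varepsilon^2)x^{1-m},\quad x\ge1,\]
and $t$ has period $4\pi/U'(1)$. At $\varepsilon=0$ we consider instead the Einstein manifold
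\[X^0=(\R^2\times\mathbb T^m,\ \bar g_0+x^2g_{\mathbb T^m}),\]
with $\mathbb T^m$ a flat torus. Its curvatures are given by~\eqref{curvatures} with $w=x^{-m-1}\le1$.

\begin{lemma}\label{flat}
If $h\in L^2(X^0)$ is $\mathbb T^m$-invariant and $Ph=0$, then $h=0$.
\end{lemma}

\begin{proof}
By elliptic estimates, $h$ lies in every $H^s$. By~\eqref{TT} and~\eqref{linearization}, it is TT and $E'(h)=0$.

The group $O(m)$ acts on invariant tensors and commutes with $P$. So the mixed part and the trace-free fiber part of $h$ lie in the kernel separately. On these $\mathring R<m+1$, and they vanish by~\eqref{koiso}. Hence $g+sh=\bar g(s)+f_s^2g_{\mathbb T^m}$ is a warped product.

The trace-free part of its Ricci tensor along the base is $-m/f_s$ times the trace-free Hessian of $f_s$. That Hessian therefore vanishes to first order in $s$. Let $\xi_s$ be the gradient of $f_s$ rotated by a right angle in the base. Then $\xi_s$ is Killing for $g+sh$ to first order, and $\xi_0=\partial_t$. With $\eta=\partial_s\xi_s|_{s=0}$, we get
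\[\mathcal L_{\partial_t}h=-\mathcal L_\eta g,\qquad\eta/x\in H^1.\]
The left side is TT, so $(\nabla^*\nabla+m+1)\eta=0$ by~\eqref{linearization}. Pairing with $\eta/x^2$ gives
\[\int|\nabla(\eta/x)|^2+\bigl(m+1-U/x^2\bigr)|\eta/x|^2=0.\]
As $U<x^2$, we have $\eta=0$. So $h$ is independent of $t$.

The $dx\,dt$ component is odd under $t\mapsto-t$, so it lies in the kernel by itself. It too vanishes by~\eqref{koiso}. We are left with
\[h=\alpha\,U^{-1}dx^2+\psi\,U\,dt^2+\kappa\,x^2g_{\mathbb T^m},\qquad\alpha+\psi+m\kappa=0,\]
where the coefficients depend only on $x$. Smoothness at $x=1$ gives $\psi(1)=\alpha(1)$.

For diagonal metrics of this form, the Einstein equations along the circle and the torus say that the logarithm $u$ of each warping function satisfies $\Delta u=m+1$. For TT variations this linearizes to $\Delta\dot u=\operatorname{div}(h(\nabla u))$. Integrating from $x=1$, we find
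\[\kappa'=2\alpha/x,\qquad x^m(U\psi'-U'\alpha)=-(m+1)\alpha(1).\]
Eliminating $\psi$ gives $(x^{2m}U\alpha)'=(m+1)\alpha(1)x^m$, so $\alpha=\alpha(1)x^{-m-1}$. Since $\kappa(1)=-2\alpha(1)/m$, the function $\kappa$ tends to $2\alpha(1)\bigl(\frac1{m+1}-\frac1m\bigr)$ at infinity. As $h\in L^2$, this forces $\alpha(1)=0$, and then $h=0$.
\end{proof}

\begin{lemma}\label{generic}
The values of $r_0$ for which~\eqref{HP} is degenerate form a closed countable subset of $(0,\infty)$.
\end{lemma}

\begin{proof}
Put $x=\cosh\rho$, $\theta=U'(1)t/2$ and $A=U/(x^2-1)$. Then
\[\bar g_\varepsilon=A^{-1}d\rho^2+A\,A(1)^{-2}\sinh^2\!\rho\,d\theta^2.\]
The function $A$ is positive, smooth in $1/x\in[0,1]$, and affine in $\varepsilon^2$. So $\bar g_\varepsilon$ is an analytic family of metrics on a fixed hyperbolic plane, in each uniform $C^j$ norm. Nondegeneracy is equivalent to invertibility of $P\colon H^2\to L^2$. It is therefore an open condition on $\varepsilon>0$.

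Identify a vector $v$ tangent to $S^m$ with the vertical vector $\varepsilon v/x$. Differentiation along the base is then given by the connection of $\bar g_\varepsilon$. Differentiation along $v$ is $(\varepsilon/x)\nabla_v^{S^m}+A_v$, where $A_v$ is the skew endomorphism exchanging base and fiber directions with $A_vy=(y\log x)v$ for horizontal $y$.

The operator $P_\varepsilon$ commutes with $O(m+1)$. An isotypic component for this group consists of the sections of a bundle of finite rank over $\R^2$, and on it the derivatives along $S^m$ act by fixed matrices. So on each component, $P_\varepsilon\colon H^2\to L^2$ is analytic for $\varepsilon\in[0,\infty)$, where the measure has density $x^m$.

At $\varepsilon=0$ the derivatives along $S^m$ disappear. Over each point of $S^m$ we obtain the operator $P$ of $X^0$ on invariant tensors. By~\eqref{koiso} zero is not in its essential spectrum, so it is invertible by Lemma~\ref{flat}. For $\varepsilon>0$ the operators are Fredholm. By the analytic Fredholm theorem, each component is degenerate only for a discrete set of $\varepsilon$. There are countably many components.
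\end{proof}

\section{Instability and renormalized volume}\label{volume}

In this section, we prove Theorem~\ref{unstable}. The first lemma is the doubling construction of Agol~\cite{Ag} and Belolipetsky--Thomson~\cite{BT}. The density of the resulting lengths was shown by Douba and Huang~\cite{DH}. We give the proof because we need wide collars.

\begin{lemma}\label{hyperbolic}
For a dense set of $\ell>0$ the following holds. For all $l$ and $T$ there is a closed connected hyperbolic $n$-manifold, of injectivity radius at least $\ell/4$, which contains $l$ disjoint copies of $Z_T$.
\end{lemma}

\begin{proof}
Consider the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Its automorphisms over $\mathbb Z[\sqrt2]$ which preserve the upper sheet form a cocompact lattice $\Gamma$. Choose integral vectors $e_1,e_2$ whose orthogonal hyperplanes $H_1,H_2$ have a common perpendicular $\sigma$, and let $\ell$ be twice its length. The values of $\ell$ so obtained are dense.

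Let $\Gamma(q)$ be the principal congruence subgroup of level $q\in\mathbb N$. For large $q$ it is torsion free, and its closed geodesics are longer than $\ell$. For $\gamma\in\Gamma(q)$, the number $\langle\gamma e_i,e_j\rangle-\langle e_i,e_j\rangle$ is divisible by $q$. Its Galois conjugate is bounded, because the conjugate form is definite. So the number is zero or has absolute value at least $q^2/C$. If it is zero and $i=j$, definiteness gives $\gamma e_i=e_i$.

Fix $L>\ell$ and take $q$ large. Then distinct translates of the same $H_i$ are at distance at least $L$. A translate of $H_1$ and a translate of $H_2$ are at distance at least $\ell/2$. Consequently $\sigma$ is at distance at least $L-\ell$ from its other translates, and from all translated hyperplanes other than $H_1$ and $H_2$.

Cut the quotient by $\Gamma(q)$ along the images of $H_1$ and $H_2$. The component containing $\sigma$ is compact with totally geodesic boundary. It contains an embedded solid cylinder about $\sigma$ of radius $(L-\ell)/2$, with both ends on the boundary. Its fundamental group is infinite and residually finite, so it has a connected finite cover $W$ of degree at least $l$.

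In the double of $W$, the lifted cylinders become disjoint tubes which contain $Z_T$ once $L$ is large. A closed geodesic of the double which crosses $\partial W$ contains a segment joining two distinct hyperplanes, so its length is at least $\ell/2$. Any other closed geodesic projects to one for $\Gamma(q)$. This gives the bound on the injectivity radius.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unstable}]
By Lemma~\ref{generic}, we can choose $\ell$ as in Lemma~\ref{hyperbolic} so that $r_-\le1/2$, $r_+>1$, and both $X^\pm$ are nondegenerate. Let $N$ contain $l$ disjoint copies of $Z_{3T}$. For $0\le j\le l$, insert $X^-$ in $j$ of them and $X^+$ in the others. The resulting smooth manifold $M$ does not depend on $j$.

We interpolate by taking $V=r^2+1-a\chi r^{1-m}$ in~\eqref{HP}, where $\chi$ is a function of $r/T$ equal to $1$ for $r\le T$ and to $0$ for $r\ge2T$. Call the resulting metric $g$. Hypotheses (i) and (ii) of Theorem~\ref{exchange} follow from Lemma~\ref{hyperbolic} and~\eqref{koiso}. The quantity in (iii) is at most $CT^{-m-1}$. So for large $T$ we obtain Einstein metrics $g^{(j)}$ on $M$.

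Each copy of $X^-$ carries the test tensor of Lemma~\ref{negative}. These tensors have disjoint supports, and they remain negative directions because $g^{(j)}-g\to0$ in $C^2$. So $P$ has at least $j$ negative eigenvalues, and their eigentensors are TT by~\eqref{TT}.

To compare volumes, let $R_g$ denote scalar curvature and put
\[\mathcal S(g)=\int_M\bigl(R_g+m(m+1)\bigr)\,d\!\vol_g.\]
The metric $g^{(j)}$ is a critical point, with $\mathcal S(g^{(j)})=-2(m+1)\vol(g^{(j)})$. Hence
\[|\mathcal S(g)-\mathcal S(g^{(j)})|\le C\|g-g^{(j)}\|_{H^2}^2\to0.\]
Let $\omega_m=\vol(S^m)$. In each tube the volume element is $r^m\,dr\,d\tau\,d\!\vol_{S^m}$, so the exchange removes volume $\ell\omega_mr_0^{m+1}/(m+1)$. Also
\[R_g+(m+1)(m+2)=r^{-m}(a\chi r)'',\]
and the integral of this over the tube is $-a\ell\omega_m$. Combining these facts, we get
\begin{gather*}
\vol(g^{(j)})=\vol(N)+jv_-+(l-j)v_++o(1),\\
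v_\pm=\frac{\ell\omega_m}{2(m+1)}\,r_\pm^{m-1}(1-r_\pm^2).
\end{gather*}
The number $v_\pm$ is the renormalized volume of $X^\pm$ relative to $Z$, a multiple of the action computed in~\cite{HP}. Since $v_+<0<v_-$, the volumes increase strictly with $j$ once $T$ is large.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} I.~Agol, \emph{Systoles of hyperbolic 4-manifolds}, arXiv:math/0612290.
\bibitem{An1} M.~T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. \textbf{73} (2006).
\bibitem{An2} M.~T. Anderson, \emph{A survey of Einstein metrics on 4-manifolds}, Handbook of Geometric Analysis, No.~3, International Press, 2010.
\bibitem{Ba} R.~H. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. \textbf{14} (2012).
\bibitem{BT} M.~Belolipetsky and S.~Thomson, \emph{Systoles of hyperbolic manifolds}, Algebr. Geom. Topol. \textbf{11} (2011).
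\bibitem{Be} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.
\bibitem{Bi} O.~Biquard, \emph{M\'etriques d'Einstein asymptotiquement sym\'etriques}, Ast\'erisque \textbf{265} (2000).
\bibitem{BK} S.~Brendle and N.~Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. \textbf{70} (2017).
\bibitem{CK} J.~S. Case and A.~Khaitan, \emph{The weighted ambient metric}, SIGMA \textbf{18} (2022).
\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the existence of a complete K\"ahler metric on noncompact complex manifolds and the regularity of Fefferman's equation}, Comm. Pure Appl. Math. \textbf{33} (1980).
\bibitem{CDK} P.~T. Chru\'sciel, E.~Delay and P.~Klinger, \emph{On non-degeneracy of Riemannian Schwarzschild--anti de Sitter metrics}, Adv. Theor. Math. Phys. \textbf{23} (2019).
\bibitem{Da} X.~Dai, \emph{Stability of Einstein metrics and spin structures}, Proceedings of the 4th International Congress of Chinese Mathematicians, Vol.~II, 2007.
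\bibitem{DH} S.~Douba and J.~Huang, \emph{Density of systoles of hyperbolic manifolds}, C. R. Math. Acad. Sci. Paris \textbf{362} (2024).
\bibitem{Fe} C.~Fefferman, \emph{Monge--Amp\`ere equations, the Bergman kernel, and geometry of pseudoconvex domains}, Ann. of Math. \textbf{103} (1976).
\bibitem{FG} C.~Fefferman and C.~R. Graham, \emph{The ambient metric}, Princeton University Press, 2012.
\bibitem{FP} J.~Fine and B.~Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. \textbf{33} (2020).
\bibitem{GJ} S.~Gelbart and H.~Jacquet, \emph{A relation between automorphic representations of $GL(2)$ and $GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{11} (1978).
\bibitem{GS} R.~E. Gompf and A.~I. Stipsicz, \emph{4-manifolds and Kirby calculus}, American Mathematical Society, 1999.
\bibitem{GPY} D.~J. Gross, M.~J. Perry and L.~G. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D \textbf{25} (1982).
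\bibitem{HJ} U.~Hamenst\"adt and F.~J\"ackel, \emph{Negatively curved Einstein metrics on Gromov--Thurston manifolds}, arXiv preprint, 2024.
\bibitem{HP} S.~W. Hawking and D.~N. Page, \emph{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. \textbf{87} (1983).
\bibitem{JL} H.~Jacquet and R.~P. Langlands, \emph{Automorphic forms on $GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
\bibitem{Kh} A.~Khaitan, \emph{The weighted ambient metric for manifolds with density}, arXiv preprint, 2023.
\bibitem{Ko} N.~Koiso, \emph{Einstein metrics and complex structures}, Invent. Math. \textbf{73} (1983).
\bibitem{Kr} K.~Kr\"oncke, \emph{On the stability of Einstein manifolds}, Ann. Global Anal. Geom. \textbf{47} (2015).
\bibitem{Ma} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.
\bibitem{Ta} C.~H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994).
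\bibitem{Vi} M.-F. Vign\'eras, \emph{Quelques remarques sur la conjecture $\lambda_1\ge1/4$}, S\'eminaire de th\'eorie des nombres, Paris 1981--82, Birkh\"auser, 1983.
\bibitem{Vo} J.~Voight, \emph{Quaternion algebras}, Springer, 2021.
\end{thebibliography}
\end{document}
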